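\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\SLtR}{\mathrm{SL}_2(\R)}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hyp}{hyp}
\DeclareMathOperator{\Leb}{Leb}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title{Dilation surfaces and their Jacobians.}
\author{Claude}
\date{Autonomous unpublished manuscript}

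\begin{abstract}
It is conjectured that almost every directional foliation of a dilation
surface is Morse--Smale, unless the surface is a translation surface.
We prove this, in every genus, for each surface whose Jacobian has no
abelian subvariety with trivial linear holonomy. This covers every
strict dilation surface with simple Jacobian and every dilation surface
with injective holonomy. In the remaining cases we reduce the
conjecture, stratum by stratum, to the existence of a single hyperbolic
closed geodesic on each surface. Both results rest on a non-divergence
theorem valid for all dilation surfaces.
\end{abstract}

\maketitle

\section*{Notations}

\begin{itemize}
\item $\Sigma$, $X$ and $Y$ are dilation surfaces of genus $g\geq 2$;
\item $\rho$ is the linear holonomy and $\eta=\log\rho\in H^1(\Sigma,\R)$;
\item $g_t=\left(\begin{smallmatrix}e^t&0\\0&e^{-t}\end{smallmatrix}\right)$,
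  $h_s=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$, and
  $\|A\|$ is the operator norm of a matrix $A$;
\item $\Hy$ is the upper half plane, with its metric of curvature $-1$;
\item on $H^1(\Sigma,\R)$, $\langle\cdot,\cdot\rangle$ is the
  intersection form, $J$ is the Hodge star and
  $\|v\|=\langle v,Jv\rangle^{1/2}$ is the Hodge norm; closed curves
  are identified with their Poincar\'e duals;
\item $c$ and $C$ are positive constants which may change from line to line.
\end{itemize}

\section{Introduction.}

A \emph{dilation surface} is obtained by gluing parallel sides of
polygons by maps $z\mapsto az+b$ with $a>0$. It has straight lines and
directions but no metric, and the first return maps of its directional
foliations are affine interval exchanges. When all the ratios $a$ can
be taken equal to $1$ it is a translation surface, and almost every
direction is uniquely ergodic \cite{KMS}. The other dilation surfaces
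are called \emph{strict}. Their typical direction should be
\emph{Morse--Smale}, which means that the leaves spiral onto finitely
many attracting and repelling closed leaves.

\begin{conjecture}
On every strict dilation surface, Lebesgue almost every direction is
Morse--Smale.
\end{conjecture}

This is Problem 6 of Duryev, Fougeron and Ghazouani \cite{DFG}, who
introduced these surfaces under the name of affine surfaces. Their
Problem 5 only asks for one hyperbolic closed geodesic, that is, one
attracting or repelling closed leaf. Even this is open.

Liousse \cite{Liousse} showed that Morse--Smale dynamics is
topologically generic among transversely affine foliations. Full measure
statements are known for particular surfaces of genus $2$ \cite{BFG,BS},
for tori with two singularities \cite{Gh1} and for one-holed tori
\cite{BG,HW}. In higher genus the available results are topological.
Tahar \cite{Tahar} obtained an open dense set of Morse--Smale directions
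on surfaces with a horizon saddle connection. Boulanger, Ghazouani and
Tahar \cite{BGT} proved that the directions of closed geodesics are
always dense, but their method does not say whether any of these
geodesics is hyperbolic.

\subsection*{Contents of the paper and results}

A dilation surface is in particular a Riemann surface. Our main result
is that its Jacobian contains the only possible obstruction to the
conjecture.

\begin{theorem}\label{main}
Let $\Sigma$ be a dilation surface. Suppose that the linear holonomy is
non-trivial on $H_1(A,\Z)$ for every non-zero abelian subvariety $A$ of
the Jacobian of $\Sigma$. Then almost every direction of $\Sigma$ is
Morse--Smale. This holds in particular in the following two cases:
\begin{enumerate}
\item $\Sigma$ is strict and its Jacobian is simple;
\item the linear holonomy is injective on $H_1(\Sigma,\Z)$.
\end{enumerate}
\end{theorem}

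The conclusion is invariant under $\SLtR$, so it is enough to check the
hypothesis on one surface of the orbit. The dilation surfaces with given
cone angles form an infinite cover of the moduli space of pointed
Riemann surfaces \cite{ABW}. By case (1), Problems 5 and 6 of \cite{DFG}
have a positive answer outside a countable union of proper complex
subvarieties of each such stratum.

The first ingredient of the proof is the following dichotomy. The moduli
space $\DD$ is described in Section \ref{basics}, and a real number $s$
stands for the direction that $h_s$ makes vertical.

\begin{theorem}\label{nondiv}
For every $\varepsilon>0$ there is a compact set $\K\subset\DD$ such
that, for every $\Sigma\in\DD$ and every bounded interval $I$,
\[
\limsup_{T\to\infty}\frac1T\Leb\big\{(t,s)\in[0,T]\times I\ :\
s\text{ is not Morse--Smale and } g_th_s\Sigma\notin\K\big\}
\leq\varepsilon|I| .
\]
\end{theorem}

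We do not prove the conjecture for all surfaces. We show, however, that
what is left of it is equivalent to Problem 5, and we settle a further
class of surfaces whatever their Jacobian.

\begin{theorem}\label{reduction}
\begin{enumerate}
\item Fix the genus and the cone angles. If every strict dilation
  surface of this type has a hyperbolic closed geodesic, then on each of
  them almost every direction is Morse--Smale.
\item For every $g$ there is a number $\lambda_g$ with the following
  property. If a strict dilation surface of genus $g$ has linear
  holonomy contained in $\lambda^{\Z}$ with $\lambda>\lambda_g$, then
  almost every direction is Morse--Smale.
\end{enumerate}
\end{theorem}

Section \ref{secnondiv} proves Theorem \ref{nondiv}. In Section
\ref{seclimit} we renormalise a hypothetical counterexample. The limit
surfaces have only flat cylinders, and we show that these cylinders span
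a factor of the Jacobian. In Section \ref{secrepel} we prove that
surfaces with such a factor are repelling, so that the counterexample
must have had the factor from the start. Section \ref{open} lists open
problems, and the appendix contains the Hodge theory that we use.

\subsection*{About the sources of the proof.}

For translation surfaces, Theorem \ref{nondiv} is a form of the
non-divergence results of \cite{KMS,EMa,MW}. Their proofs use lengths
and area, which we lack. We use Delaunay triangulations instead, and our
three types of degenerating triangles are those of \cite{BGT}. The
subharmonicity of Hodge norms comes from Forni \cite{Forni}, and its use
to split invariant subbundles from Eskin and Mirzakhani
\cite[Appendix A]{EMi} and Filip \cite{Filip}. The orthogonality of
cylinders to classes of constant norm appears in \cite{Aul}. Section
\ref{secrepel} plays the role of the isolation theorem of Eskin,
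Mirzakhani and Mohammadi \cite{EMM}, but it uses no classification of
measures.

\section{Dilation surfaces.}\label{basics}

\subsection{Basics.}

\begin{definition}
A \textbf{dilation surface} is a closed connected oriented surface
$\Sigma$ with a finite set $S$, together with an atlas on
$\Sigma\setminus S$ whose transition maps are of the form
$z\mapsto az+b$ with $a>0$. Each point of $S$ is required to be a
Euclidean cone point whose angle is a multiple of $2\pi$.
\end{definition}

This is the class studied in \cite{DFG}, except that we allow
\emph{marked points}, of angle $2\pi$. The ratios $a$ define the
\emph{linear holonomy} $\rho:H_1(\Sigma,\Z)\to\R_+^*$, and $\Sigma$ is
strict when $\eta\neq0$. A \emph{saddle connection} is a straight
segment meeting $S$ exactly at its ends. A \emph{closed geodesic} is a
closed straight line avoiding $S$. It is \emph{flat} if its linear
holonomy is $1$, and \emph{hyperbolic} otherwise. The group $\SLtR$ acts
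on surfaces by composition with the charts.

\begin{definition}
A direction is \textbf{Morse--Smale} if it contains no saddle connection
and if there are finitely many hyperbolic closed leaves such that every
half-leaf either ends in $S$ or has one of them as its limit set.
\end{definition}

\subsection{Triangulations.}

All triangulations have vertex set $S$ and saddle connections as edges.

\begin{theorem*}[Veech \cite{V2}, see the appendix of \cite{DFG}]
A dilation surface can be triangulated if and only if it contains no
cylinder of angle at least $\pi$. It then has a \emph{Delaunay}
triangulation, in which every triangle is inscribed in an open disc
immersed in $\Sigma\setminus S$.
\end{theorem*}

In a Delaunay triangulation, the two angles opposite an edge add up to
at most $\pi$. Every surface can be triangulated once enough points are
marked, and a direction that is Morse--Smale after marking was so
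before. We therefore assume that all surfaces can be triangulated. The
number of triangles is $N=4g-4+2|S|$. Saddle connections with disjoint
interiors are pairwise non-homotopic, so there are at most $3N/2$ in any
such family.

Let $\DD$ be the moduli space of triangulable surfaces with given genus
and cone angles. A triangle is determined up to dilation by the
directions of its sides. For each gluing pattern, these directions range
over an open subset of a torus, which we call a \emph{chart}. The
parameters for which the cone points are Euclidean form a closed subset
of the chart. These subsets make $\DD$ a locally compact orbifold on
which $\SLtR$ acts continuously, see \cite{V1} and \cite[\S4]{Gh2}.

Let $\K_\alpha\subset\DD$ be the set of surfaces having a triangulation
with all angles at least $\alpha$. These sets are compact, their
interiors exhaust $\DD$, and $A\K_\alpha\subset\K_{\alpha/\|A\|^2}$.

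\subsection{Cylinders.}

A hyperbolic closed geodesic lies in a \emph{dilation cylinder}, the
quotient of a sector by a map $z\mapsto\lambda z$. It persists under
small changes of the surface and of the direction. Let
$\hyp(X)\in[0,1]$ be the proportion of directions of $X$ that carry a
hyperbolic closed geodesic. This function is lower semicontinuous. Its
zero set $\NN$ is closed and $\SLtR$-invariant, and consists of the
surfaces all of whose closed geodesics are flat.

\begin{lemma}\label{angle}
On a surface of $\K_\alpha$, dilation cylinders have angle at most
$\pi-\alpha$.
\end{lemma}

\begin{proof}
Take a cylinder of angle $\theta<\pi$. A line which meets it and is
parallel to one of its closed geodesics stays in it forever on one side,
so it is not a saddle connection. A closed geodesic of the cylinder
crosses two sides of some triangle. Their directions thus lie in an arc
of length $\pi-\theta$, and the triangle has an angle at most
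$\pi-\theta$.
\end{proof}

We shall also use the main result of \cite{BGT}.

\begin{theorem*}[Boulanger--Ghazouani--Tahar]
On every dilation surface, the directions of closed geodesics are dense.
\end{theorem*}

\subsection{Obtuse triangulations.}

\begin{lemma}\label{obtuse}
Suppose that every triangle of a Delaunay triangulation is obtuse, and
that in each of them the line of direction $\theta$ through the obtuse
vertex crosses the interior of the opposite side. Then $\theta$ is
Morse--Smale.
\end{lemma}

\begin{proof}
Call \emph{long} the side opposite the obtuse angle. No edge is long for
both of its triangles. Orient the leaves. A triangle is \emph{merging}
if they exit through its long side, and \emph{splitting} if they enter
through it. The triangle that follows a merging one is entered through a
short side. So it is merging too, and it does not depend on the leaf. A
leaf that meets a merging triangle therefore never hits $S$, and ends up
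in a cycle of merging triangles. A leaf issued from $S$ starts in a
merging triangle, so there is no saddle connection.

The return map of a cycle is an increasing affine contraction of a
closed edge into itself. If its fixed point were an endpoint, the
triangles of the cycle would close up around a point of $S$ with no
corner containing the direction $\theta$, which is impossible. So the
cycle carries a hyperbolic closed leaf, which attracts every leaf in it.

Symmetrically, a splitting triangle has a unique predecessor. A
half-leaf that meets only splitting triangles thus stays in one cycle of
them. The return map of this cycle is expanding, so the half-leaf is its
closed leaf. The same arguments apply to the opposite orientation.
\end{proof}

\section{Non-divergence.}\label{secnondiv}

This section is devoted to the proof of Theorem \ref{nondiv}. We first
show that certain local configurations are rare, and then that a surface
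avoiding them is either non-degenerate or covered by Lemma \ref{obtuse}.

\subsection{Two invariants of a saddle connection.}

Let $\sigma$ be an oriented saddle connection of $X$, and $\bar\sigma$
the same with the opposite orientation. Develop $\sigma$ onto a segment
$[P,Q]$. An open convex set bordering this segment on its left is
\emph{free} if the inverse of the developing map extends to an immersion
of that set in $X\setminus S$. By uniqueness of the extension, a free
set does not contain a singular point reached from $\sigma$ along a
segment or through a triangle.

Let $\phi(\sigma)$ be the infimum of the angles $\phi$ such that the
circular cap of points seeing $[P,Q]$ under an angle larger than $\phi$
is free. If a Delaunay triangle lies on the left of $\sigma$, then
$\phi(\sigma)$ is its angle opposite $\sigma$. Let $R(\sigma)$ be the
largest radius of a free half-disc centred at $P$, with diameter on the
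line $PQ$. It is at most the length of any saddle connection leaving $P$
into that half plane, so it is finite. Set
\[
a(\sigma)=\log\tan\frac{\phi(\sigma)}2,\qquad
u(\sigma)=\log\frac{R(\sigma)}{|\sigma|}.
\]
These numbers do not depend on the choice of development.

\begin{lemma}\label{invariants}
\begin{enumerate}
\item Replacing $X$ by $AX$ changes $a(\sigma)$ and $u(\sigma)$ by at
  most $2\log\|A\|$.
\item At most $3N$ oriented saddle connections satisfy
  $a(\sigma)+a(\bar\sigma)<0$.
\item At most $3N$ oriented saddle connections satisfy $u(\sigma)\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $A$ changes the tangent of half of any angle by a factor at
most $\|A\|^2$, and lengths by a factor at most $\|A\|$. This gives (1).
For (2) and (3) it suffices to show that two such saddle connections
$\sigma,\sigma'$ do not cross. If they do, develop them as the diagonals
of a convex quadrilateral. In case (2) we have
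$\phi(\sigma)+\phi(\bar\sigma)<\pi$, so the angles of the quadrilateral
at the ends of $\sigma'$ add up to less than $\pi$. The same holds at
the ends of $\sigma$, which is absurd. In case (3) suppose that
$|\sigma'|\leq|\sigma|$. One end of $\sigma'$ lies on the left of
$\sigma$ within distance $2|\sigma|$ of $P$, so $u(\sigma)\leq\log2$.
\end{proof}

\subsection{Rare configurations.}

Fix $\Sigma$, the interval $I$, a sequence $T_j\to\infty$ and a
non-principal ultrafilter. The \emph{density} of a Borel set
$\mathcal Y\subset\DD$ is the limit along the ultrafilter
\[
\dens\mathcal Y=\lim_j\frac1{T_j|I|}
\Leb\{(t,s)\in[0,T_j]\times I: g_th_s\Sigma\in\mathcal Y\}.
\]
It is finitely additive. It is invariant under every $g_\ell h_r$,
because $g_\ell h_rg_th_s=g_{t+\ell}h_{s+re^{-2t}}$. We consider the
following sets of surfaces.

\begin{itemize}
\item $\mathcal A(M,L)$: some Delaunay edge has $|a(\sigma)|\leq M$ and
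  $a(\bar\sigma)\leq-L$.
\item $\mathcal S(\delta,L)$: some saddle connection $\sigma=(x,y)$ has
  $u(\sigma)\geq L$ and slope $|y/x|>\delta$.
\item $\mathcal B(M,L)$: there are saddle connections $\sigma,\sigma'$
  with the same origin such that $u(\sigma)\geq L$, the angle from
  $\sigma$ to $\sigma'$ lies in $[1/M,\pi-1/M]$, and
  $|\sigma'|\leq MR(\sigma)$.
\item $\mathcal C(\beta)$: the vertical direction is not Morse--Smale,
  and some Delaunay triangulation is \emph{$\beta$-flat}, meaning that
  each triangle has an angle at least $\pi-\beta$.
\end{itemize}

\begin{proposition}\label{rare}
For fixed $M$ and $\delta$, the densities of $\mathcal A(M,L)$,
$\mathcal S(\delta,L)$ and $\mathcal B(M,L)$ tend to $0$ as
$L\to\infty$. The density of $\mathcal C(\beta)$ tends to $0$ as
$\beta\to0$. The convergence is uniform in $\Sigma$, $I$ and $(T_j)$.
\end{proposition}

\begin{proof}
Throughout, $k$ is an arbitrary positive integer.

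\smallskip\noindent\emph{The set $\mathcal A$.}
Let $X\in\mathcal A(M,L)$. The Delaunay triangle on the left of $\sigma$
has its opposite angle bounded away from $0$ and $\pi$. So there is a
finite set $F$, depending only on $M$, which contains an $r$ such that
on $h_rX$ the vertical line through the apex enters this angle at a
definite angle from both sides. On $g_\ell h_rX$ the apex sees $\sigma$
under an angle at least $\pi-Ce^{-2\ell}$. With Lemma
\ref{invariants}(1) this gives, on that surface and for $\ell\geq0$,
\[
|a(\sigma)-2\ell|\leq C_0,\qquad a(\bar\sigma)\leq-L+2\ell+C_0,
\]
where $C_0$ depends only on $M$. Let $\mathcal Y_\ell$ be the set of
surfaces having a $\sigma$ with $a(\sigma)+a(\bar\sigma)<0$ and
$|a(\sigma)-2\ell|\leq C_0$. By Lemma \ref{invariants}(2), a surface
lies in at most $3N$ of the sets $\mathcal Y_{j(C_0+1)}$,
$1\leq j\leq k$. One of them, $\mathcal Y_\ell$, thus has density at
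most $3N/k$. If $L>4k(C_0+1)+2C_0$, then $\mathcal A(M,L)$ is covered by
the sets $(g_\ell h_r)^{-1}\mathcal Y_\ell$ with $r\in F$. Its density
is then at most $3N|F|/k$.

\smallskip\noindent\emph{The set $\mathcal S$.}
Let $r_j=3j/\delta$ for $1\leq j\leq k$. A given vector has slope larger
than $\delta$ after at most one of the shears $h_{r_j}$. If $L$ is large
in terms of $k$ and $\delta$, a saddle connection with $u\geq L$ on some
$h_{r_j}X$ has $u\geq1$ on $X$. So $h_{r_j}X\in\mathcal S(\delta,L)$ for
at most $3N$ values of $j$, and the density is at most $3N/k$.

\smallskip\noindent\emph{The set $\mathcal B$.}
By the previous case, we may consider only surfaces of $\mathcal B(M,L)$
on which the slope of $\sigma$ is below a small constant depending on
$M$. Then $\sigma'$ makes a definite angle with the horizontal. So there
is a finite set $F$, depending only on $M$, which contains an $r$ such
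that on $h_rX$ the slope of $\sigma$ is at most $1$ and the horizontal
component of $\sigma'$ is at most $R(\sigma)/4$ in size. Since
$R(\sigma)\leq|\sigma'|$ on every surface of the orbit, there is
$\ell=\ell(M)$ such that applying $g_\ell$ to $h_rX$ multiplies
$R(\sigma)$ by at most $e^\ell/3$. It multiplies $|\sigma|$ by at least
$e^\ell/\sqrt2$, so it lowers $u(\sigma)$ by more than $1/2$.

It is therefore enough to bound, for large $L$, the density of the set
$\mathcal Z$ of surfaces having a $\sigma$ with $u(\sigma)\geq L+1$ for
which $g_\ell$ lowers $u(\sigma)$ by at least $1/2$. Put
\[
U(X)=\sum_\sigma\max(u(\sigma)-L,0).
\]
For $L\geq2\ell+1$, at most $3N$ saddle connections contribute to $U(X)$
or $U(g_\ell X)$. The matrix $g_\ell$ multiplies $R(\sigma)$ by at most
$e^\ell$. So it raises $u(\sigma)$ by at most $\delta^2$ if the slope of
$\sigma$ is at most $\delta$, and by at most $2\ell$ in any case. Hence,
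for every $\delta>0$,
\[
U(g_\ell X)-U(X)\leq-\tfrac12\mathbf 1_{\mathcal Z}(X)+3N\delta^2
+6N\ell\,\mathbf 1_{\mathcal S(\delta,L-2\ell)}(X).
\]
Take $X=g_th_s\Sigma$ and integrate over $[0,T_j]\times I$. The left
side telescopes and $U\geq0$, so its integral is bounded below
independently of $j$. We get
$\dens\mathcal Z\leq6N\delta^2+12N\ell\dens\mathcal S(\delta,L-2\ell)$.
Let $L\to\infty$ and then $\delta\to0$.

\smallskip\noindent\emph{The set $\mathcal C$.}
By Lemma \ref{obtuse}, the directions of a $\beta$-flat surface that are
not Morse--Smale lie in $N$ arcs of length $\beta$. If $\beta$ is small
in terms of $k$, it follows that at most $N$ of the surfaces
$h_1X,\dots,h_kX$ lie in $\mathcal C(\beta)$. The density is at most
$N/k$.
\end{proof}

\subsection{Degenerating triangulations.}

\begin{proposition}\label{degenerate}
Let $(L_M)$ be any sequence, and suppose that $X_k$ lies outside
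$\mathcal A(M,L_M)\cup\mathcal B(M,L_M)$ for all integers
$1\leq M\leq k$. Choose a Delaunay triangulation of each $X_k$. Along a
subsequence, either all its angles stay bounded away from $0$, or each
triangle has an angle tending to $\pi$.
\end{proposition}

\begin{proof}
We may assume that the gluing pattern is constant and that all angles
and directions converge. Call a triangle \emph{fat}, a \emph{needle} or
\emph{flat} according as zero, one or two of its angles tend to $0$.
Take an edge whose opposite angles tend to $\phi$ and $\phi'$, so that
$\phi+\phi'\leq\pi$. If $0<\phi<\pi$, then $\phi'>0$ because the sets
$\mathcal A$ are avoided. We then call the edge \emph{regular}. The
regular edges are the sides of fat triangles and the long sides of
needles. If there is no needle, connectedness shows that all triangles
are fat or all are flat. We suppose that there is a needle, and show
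that $X_k\in\mathcal B(M,L_M)$ for some $M$ and all large $k$.

\smallskip\noindent\emph{The strip.}
Let $E_j$ be an oriented regular edge with origin $P_j$, and $T_j$ the
triangle on its left. If the other side of $T_j$ at $P_j$ is regular,
call it $E_{j+1}$ and put $P_{j+1}=P_j$. Otherwise $T_j$ is a needle
with short side $[P_j,P_{j+1}]$, and $E_{j+1}$ is its other long side,
with origin $P_{j+1}$. This rule permutes the oriented regular edges. We
follow a cycle, of period $q$, in which the second case occurs.

Glue the triangles $T_j$, $j\in\Z$, into a strip and develop it with
$|E_0|=1$. The strip is bounded by the \emph{base}, which is the chain
of short sides joining the points $P_j$, and by a \emph{far boundary}.
For $j$ in a bounded range, the edges $E_j$ have length comparable to
$1$, the points $P_j$ are at distance $o(1)$ from each other, and the
far boundary is at distance at least $c$ from them. The limit directions
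$\theta_j\in\R$ of the $E_j$ form a non-decreasing sequence with steps
smaller than $\pi$. The number $\Theta=\theta_{j+q}-\theta_j$ is a
multiple of $2\pi$.

We claim that some saddle connection $\sigma$ of length $o(1)$, issued
from a point $P$ of the base, has on its left a half-disc of radius $c$
centred at $P$ and immersed in the strip. This is enough. Indeed, it
gives $u(\sigma)\to\infty$. The half-disc is covered near $P$ by corners
whose limit angles are less than $\pi$. So some edge $\sigma'$, of
length at most $C$, enters it from $P$ at a definite angle from its
diameter. Rotating the surfaces does not affect the claim.

\smallskip\noindent\emph{The case $\Theta>0$.}
Rotate so that no $\theta_j$ is a multiple of $\pi$. Let
$j_0,\dots,j_1$ be the indices with $0<\theta_j<\pi$, and let $P$ be the
highest of the points $P_{j_0},\dots,P_{j_1}$. The edges
$E_{j_0},\dots,E_{j_1}$ cut the upper half-disc of radius $c$ centred at
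$P$ into pieces lying in $T_{j_0-1},\dots,T_{j_1}$. So this half-disc is
immersed in the strip.

Now turn its right-hand radius clockwise about $P$. The edges $E_j$
crossed by a segment have directions within a half turn of each other.
So the radius only meets triangles in a bounded range of indices and,
for $c$ small, it never reaches the far boundary. It must touch the base
away from $P$, at the latest when it runs along the short side at $P$.
At the first contact it passes through a vertex, at distance $o(1)$ from
$P$. This gives $\sigma$, and the last half turn swept out is the
required half-disc.

\smallskip\noindent\emph{The case $\Theta=0$.}
All the $T_j$ are needles, and we may assume that the $E_j$ are
asymptotically vertical. Short sides also occur on the far boundary,
since otherwise the needles would close up around their common apex with
total angle $o(1)$. All short sides have bounded slope. The developed
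strip is therefore the region between two graphs, and it is invariant
under the dilation $\psi$ that sends $E_0$ to $E_q$.

The vertices lie on finitely many $\psi$-invariant lines of bounded
slope. Near $P_0$, the lines through the base and those through the far
boundary are at vertical distance $1+o(1)$. So the fixed point of
$\psi$, if it exists, is at distance at least $c$. Take the highest line
through the base and a vertex $P$ on it near $P_0$. The half-disc of
radius $c$ centred at $P$ above this line lies in the strip, if $c$ is
small. The line also contains $\psi^{\pm1}(P)$, hence a saddle
connection $\sigma$ of length $o(1)$ leaving $P$ to the right.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nondiv}]
By Proposition \ref{rare}, we can choose $L_M$ and $\beta$, depending
only on $N$ and $\varepsilon$, such that
\[
\dens\big(\mathcal A(M,L_M)\cup\mathcal B(M,L_M)\big)
\leq\varepsilon2^{-M-1},\qquad
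\dens\mathcal C(\beta)\leq\varepsilon/2 .
\]
By Proposition \ref{degenerate} there is an integer $k$ such that every
surface outside $\bigcup_{M\leq k}\mathcal A(M,L_M)\cup\mathcal B(M,L_M)$
lies in $\K_{1/k}$ or is $\beta$-flat. So the surfaces outside
$\K_{1/k}$ whose vertical direction is not Morse--Smale have density at
most $\varepsilon$. The sequence $(T_j)$ was arbitrary.
\end{proof}

\section{Limit surfaces.}\label{seclimit}

\subsection{A random walk.}

For $\tau=s+ie^{-2t}\in\Hy$ put $\Sigma_\tau=g_th_s\Sigma$. Its
holomorphic coordinate is $x+\tau y$, where $(x,y)$ are the coordinates
of $\Sigma$. We call $\Hy$ the \emph{half plane of $\Sigma$}. If
$\Sigma_{\tau'}=A\Sigma_\tau$ with $A=g_\ell h_r$ the matrix relating
them, then $\dist(\tau,\tau')=2\log\|A\|$. The proportion of directions
of $\Sigma_\tau$ that belong to a given set of values of $s$ is the
harmonic measure of that set seen from $\tau$.

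Let $\tau_0=i$, and let $\tau_{n+1}$ be uniformly distributed on the
hyperbolic circle of radius $1$ about $\tau_n$. Then
$X_n=\Sigma_{\tau_n}$ is a Markov chain on $\DD$. The sequence
$\log\operatorname{Im}\tau_n$ is a random walk with bounded steps and
negative drift, so $\tau_n$ converges almost surely to a point
$\tau_\infty\in\R$. Harmonic functions are martingales along the walk.
Hence the law of $\tau_\infty$ given $\tau_n$ is the harmonic measure
seen from $\tau_n$.

\begin{lemma}\label{walk}
For every $\varepsilon>0$ there is a compact set $\K\subset\DD$ such
that, for every $\Sigma\in\DD$,
\[
\limsup_{T\to\infty}\frac1T\sum_{n<T}
\PP(\tau_\infty\text{ is not Morse--Smale and }X_n\notin\K)
\leq\varepsilon .
\]
\end{lemma}

\begin{proof}
Write $\tau_n=x_n+iy_n$. The variable $(\tau_\infty-x_n)/y_n$ has the
standard Cauchy law. Choose $b$ such that, for each $n$, we have
$|\tau_\infty|\leq b$ and $|\tau_\infty-x_n|\leq by_n$ with probability
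at least $1-\varepsilon/2$.

The expected number of visits to the unit disc about a point $z$ is at
most $C\operatorname{Im}z$. Indeed, by transience it is at most $C$
times the probability of one visit. After a visit, with probability
bounded below, $\tau_\infty$ lands within $\operatorname{Im}z$ of
$\operatorname{Re}z$. As the conditional density of $\tau_\infty$ is at
most $1/y_n$, we get for every integer $j\geq0$
\[
\sum_n\PP\big(\tau_\infty\in ds,\ |s-x_n|\leq by_n,\
e^{-2j-2}<y_n\leq e^{-2j}\big)\leq C_b\,ds .
\]
On the event in this formula, $X_n$ is the image of $g_th_s\Sigma$ by a
matrix of norm at most $C_b$, for every $t\in[j,j+1]$. For $n<T$ only
values $j<T$ occur, and the expected number of $n$ with $y_n>1$ is
finite. Apply Theorem \ref{nondiv} with $I=[-b,b]$ and
$\varepsilon/(4bC_b)$, and enlarge the compact set by the matrices of
norm at most $C_b$.
\end{proof}

Let $\mathcal E$ be the event that the direction $\tau_\infty$ carries
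no hyperbolic closed geodesic. Outside $\mathcal E$, the point
$\tau_\infty$ is interior to the interval of directions of a dilation
cylinder. The angle of this cylinder on $X_n$ tends to $\pi$, so $X_n$
leaves every compact set by Lemma \ref{angle}. Comparing with Lemma
\ref{walk}, we find that
\begin{equation}\label{hypMS}
\text{almost every direction with a hyperbolic closed geodesic is
Morse--Smale.}
\end{equation}
Conversely, every Morse--Smale direction has a hyperbolic closed
geodesic. So $\mathcal E$ is, up to a null set, the event that
$\tau_\infty$ is not Morse--Smale.

\subsection{The limit measure.}\label{limitmeasure}

From now on we assume that $\PP(\mathcal E)>0$. Fix a non-principal
ultrafilter on the integers $T$. The \emph{frequency} of a random set of
times is the limit along it of $1/T$ times the expected number of these
times in $[0,T)$. Define a measure $m$ on $\DD$ by
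\[
\int f\,dm=\lim_T\frac1T\sum_{n<T}\EE f(X_n)
\]
for $f$ continuous with compact support. Let $\K^0$ be the compact set
given by Lemma \ref{walk} for $\varepsilon=1/2$.

\begin{proposition}\label{measure}
The measure $m$ is finite, non-zero, stationary for the chain and
carried by $\NN$. If $\Sigma$ is strict, so is $m$-almost every surface.
Started from any point of $\NN$, the chain almost surely visits $\K^0$.
\end{proposition}

\begin{proof}
Stationarity holds because the steps are continuous and bounded. By
Lemma \ref{walk} the total mass is $\PP(\mathcal E)$. The martingale
$\hyp(X_n)$ tends to $0$ on $\mathcal E$, and $X_n$ diverges outside
$\mathcal E$. As $\hyp$ is lower semicontinuous, $m$ is carried by
$\NN$. If $\eta\neq0$, then $\inf_n\|\eta\|_{\tau_n}>0$ almost surely by
Lemma \ref{lower}, so $m$ gives no mass to translation surfaces.

A surface of $\NN$ has no Morse--Smale direction. By Lemma \ref{walk}
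the chain started there visits $\K^0$ with probability at least $1/2$.
Since it stays in $\NN$, it does so almost surely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
Let $\Sigma$ be a strict surface on which the directions that are not
Morse--Smale have positive measure. By \eqref{hypMS}, it contains no
cylinder of angle at least $\pi$, so it can be triangulated without
marked points. By Proposition \ref{measure}, the closure of its orbit
contains a strict surface $X\in\NN\cap\K^0$. This proves (1).

In genus $g$ there are finitely many strata without marked points. On
their compact sets $\K^0$, the homology is generated by curves with
holonomy in $[1/\lambda_g,\lambda_g]$, for some $\lambda_g$. If the
holonomy of $\Sigma$ lies in $\lambda^\Z$, then so does that of $X$.
Since $X$ is strict, $\lambda\leq\lambda_g$. This proves (2).
\end{proof}

\subsection{The span of the cylinders.}

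Abelian subvarieties of the Jacobian correspond to rational
$J$-invariant subspaces of $H^1(\Sigma,\R)$, and such subspaces are
symplectic. For a symplectic subspace $V$, let $p_V$ be the projection
onto $V$ along its symplectic complement. The holonomy is trivial on the
subvariety defined by $V$ exactly when $p_V\eta=0$. We say that a
non-zero rational subspace is \emph{split on $X$} if it is $J$-invariant
at every point of the half plane of $X$.

For $X\in\NN$, let $V(X)$ be the span of the closed geodesics of $X$.

\begin{proposition}\label{span}
For $m$-almost every $X$, the subspace $V=V(X)$ is split on $X$ and
$p_V\eta=0$. Moreover $p_V\omega=0$ for every complex class $\omega$
that is holomorphic at every point of the half plane of $X$.
\end{proposition}

\begin{proof}
Let $X\in\NN$. It has closed geodesics in infinitely many directions, by
\cite{BGT}. Two of them in different directions always cross with the
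same sign. If $V(X)$ were zero, they would all be disjoint, and two of
them would be homotopic in $X\setminus S$. But homotopic flat closed
geodesics are parallel. So $V(X)\neq0$. As the closed geodesics are
flat, $\eta$ is orthogonal to $V(X)$ for the intersection form.

Let $f(X)$ be the logarithm of the covolume of the integer lattice of
$V(X)$, for the Hodge norm. It has bounded increments along the chain.
Truncating $f$ and using stationarity and dominated convergence, we get
$\int(\EE_Xf(X_1)-f(X))\,dm(X)=0$. By Lemma \ref{harmonic}, $f$ is
subharmonic and real analytic on each half plane. So it is harmonic on
the half plane of almost every $X$.

A closed geodesic $\gamma$ lies in a flat cylinder, and $\|\gamma\|^2$
is at most the inverse of the conformal modulus of this cylinder. The
modulus is unbounded on the half plane, so
$\inf_\tau\|\gamma\|_\tau=0$. Lemma \ref{harmonic} now shows that $V$ is
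split on $X$. Finally, a class $\omega$ as in the statement has constant
norm $(i\langle\omega,\bar\omega\rangle)^{1/2}$. Hence
$\langle\omega,\gamma\rangle=0$ for every $\gamma$, and $p_V\omega=0$.
\end{proof}

\section{Split Jacobians are repelling.}\label{secrepel}

In this section we prove Theorem \ref{main}. We keep the assumption
$\PP(\mathcal E)>0$. The hypothesis of the theorem implies that
$p_V\eta\neq0$ for every $V$ that is split on $\Sigma$, and we look for
a contradiction.

There are finitely many charts and countably many rational subspaces. So
we can find a compact subset $G$ of a chart, with $m(G)>0$, on which
$V(X)$ is a constant subspace $V_0$ and the conclusions of Proposition
\ref{span} hold. Fix a compact set $\K$ containing $G$ and $\K^0$ in its
interior. Choose an integer $q\geq1$ such that $qp_{V_0}$ is integral.
Let $\VV$ be the set of non-zero symplectic subspaces
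$V\subset H^1(\Sigma,\R)$ such that $qp_V$ is integral.

\subsection{Depth.}

For $V\in\VV$ let $\nu_V(\tau)$ be the Hodge operator norm of
$\frac12(p_V+Jp_VJ)$ on $\Sigma_\tau$. It vanishes exactly where $V$ is
$J$-invariant. The \emph{depth} $d_V(\tau)$ is the mean of $-\log\nu_V$
over the hyperbolic disc of radius $1$ about $\tau$. It is infinite if
$V$ is split on $\Sigma$. Otherwise $-\log\nu_V$ is superharmonic by
Lemma \ref{defect}, and the depth is finite. Averages over discs and
over circles commute, so $d_V(\tau_n)$ is then a supermartingale.

\begin{lemma}\label{depth}
Suppose that $d_V(\tau)\geq0$.
\begin{enumerate}
\item We have $d_V\geq-C$ and $\nu_V\leq Ce^{-c\,d_V(\tau)}$ on the
  closed unit disc about $\tau$.
\item For a given $\tau$ there are finitely many such $V\in\VV$. If
  $\Sigma_\tau\in\K$, there are at most $B$ of them, where $B$ depends
  only on $\K$ and $q$.
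\end{enumerate}
\end{lemma}

\begin{proof}
We have $\nu_V\leq1$ somewhere in the unit disc, and there
$\|p_V\|\leq3$ by Lemma \ref{defect}. Hence
$\nu_V(\tau')\leq\|p_V\|_{\tau'}\leq3e^{1+\dist(\tau,\tau')}$ for all
$\tau'$. This gives the first bound in (1). It also gives (2), because
$qp_V$ is integral. The function $C-\log\nu_V$ is non-negative and
superharmonic on the disc of radius $3$. Its value at a point of the
unit disc is at least its mean over the disc of radius $2$ about that
point, hence at least $c\,d_V(\tau)$.
\end{proof}

The next lemma says that depth cannot be acquired quickly, even during
an excursion out of $\K$.

\begin{lemma}\label{propagation}
There are $\kappa\in(0,1)$ and $L_0$ with the following property. If
$\Sigma_\tau\in\K$ and $d=d_V(\tau)$ satisfies $L_0\leq d<\infty$, then
$d_V(\tau')\geq\kappa d$ whenever $\dist(\tau,\tau')\leq\kappa d$.
\end{lemma}

\begin{proof}
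Cover $\K$ by finitely many compact subsets of charts, and let
$X=\Sigma_\tau$ lie in one of them. In the cohomology of this chart, $V$
belongs to a fixed finite set, by the bound on $\|p_V\|$ above.

Every point $Y$ of the chart defines a Riemann surface and a half plane,
even if its cone points are not Euclidean. Let $\Phi(Y)$ be the
integral, over the unit disc of this half plane, of the squared
Hilbert--Schmidt norm of $p_V+Jp_VJ$. The complex structures involved
are given by Beltrami coefficients which are constant on each triangle
and real analytic in the parameters. So $\Phi$ is real analytic. By
analytic continuation, it vanishes exactly when $V$ is split on $Y$.

By Lemma \ref{depth}, $\Phi(X)\leq Ce^{-cd}$. \L ojasiewicz's inequality
\cite{Loj} states that, on a compact set, a real analytic function is
bounded below in absolute value by a constant times a power of the
distance to its zero set. So for large $d$ there is a point $Y$ of the
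chart, within $Ce^{-c'd}$ of $X$, on which $V$ is split. Here $c'>0$
depends only on $\K$ and $q$.

The map $X\to Y$ that is affine on each triangle has derivative within
$Ce^{-c'd}$ of a dilation. For $A\in\SLtR$ with
$\|A\|^2\leq e^{c'd/2}$, the same map $AX\to AY$ is therefore
$(1+Ce^{-c'd/2})$-quasiconformal, and the two Hodge norms agree up to
this factor. The projection $p_V$ is orthogonal on $AY$. So
$\nu_V\leq Ce^{-c'd/2}$ on $AX$, which proves the lemma.
\end{proof}

\begin{lemma}\label{drift}
There are $c_0>0$ and a neighbourhood of $G$ such that, for every $Y$ in
this neighbourhood on which $V_0$ is not split, the walk on the half
plane of $Y$ satisfies $\EE\,d_{V_0}(\tau_1)\leq d_{V_0}(i)-c_0$.
\end{lemma}

\begin{proof}
Write $p=p_{V_0}$ and $\nu=\nu_{V_0}$. The \emph{gain} at $z$ is the
mean of $\log\nu$ on the unit circle about $z$, minus $\log\nu(z)$. The
number $d_{V_0}(i)-\EE\,d_{V_0}(\tau_1)$ is the mean of the gain over
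the unit disc. If the lemma fails, there are surfaces $Y_k\to Y\in G$
and points $z_k\to z$, with $\nu(z_k)\neq0$, at which the gain tends to
$0$.

Lemma \ref{defect}(2) provides unit vectors $\omega_k,\omega_k'$, which
we may assume converge to $\omega,\omega'$. On $Y$ we get
$Z_\tau\omega=Z_\tau\omega'=0$ on the unit circle about $z$, hence for
all $\tau$. So $\omega$ and $\omega'$ are holomorphic on the whole half
plane of $Y$, and $p\omega=p\omega'=0$ by Proposition \ref{span}. But
$p^+=p$ on $Y$, so Lemma \ref{defect}(2) gives
$\|p\omega\|+\|p\omega'\|\geq1$.
\end{proof}

\subsection{Proof of Theorem \ref{main}.}

Call a time $n$ a \emph{return} if $X_n\in\K$. Given $L$, call a return
\emph{deep for $V$} if $V\in\VV$ is not split on $\Sigma$,
$d_V(\tau_n)\geq L$, and the conditional expectation of
$d_V(\tau_{n+1})$ is at most $d_V(\tau_n)-c_0$. We estimate the
frequency of deep returns in two ways.

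\smallskip\noindent\emph{Step 1: for every $L$, deep returns have
frequency at least $m(G)/2$.}

Let $O\subset\K$ be a small open neighbourhood of $G$. The times with
$X_n\in O$ have frequency at least $m(G)$. At such a time $V_0$
corresponds to some $V\in\VV$. If $O$ is small enough, then $d_V\geq L$
and Lemma \ref{drift} applies. So the return is deep unless $V$ is split
on $\Sigma$.

By Lemma \ref{depth}, only finitely many $V\in\VV$ are split on
$\Sigma$. For each of them $p_V\eta\neq0$, so
$\inf_n\|p_V\eta\|_{\tau_n}>0$ almost surely by Lemma \ref{lower}. On
the other hand $p_{V_0}\eta=0$ on $G$, so $\|p_V\eta\|_{\tau_n}$ is as
small as we like when $O$ is small. The times at which $V$ is split thus
have arbitrarily small frequency.

\smallskip\noindent\emph{Step 2: two kinds of rare times.}

Let $\ell$ be an integer. A time $n$ is of the \emph{first kind} if none
of $n,\dots,n+\ell$ is a return but some later time is. It is of the
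\emph{second kind} if it is a return and $\kappa L\leq d_V(\tau_n)<L$
for some $V\in\VV$. Let $f_1$ and $f_2$ be their frequencies.

Outside $\mathcal E$ there are finitely many returns, so this event does
not contribute to $f_1$. Let $w_\ell(X)$ be the probability that the
chain started at $X$ avoids the interior of $\K$ at times
$0,\dots,\ell$. This function is upper semicontinuous, so Lemma
\ref{walk} and the Markov property give $f_1\leq\int w_\ell\,dm$. By
Proposition \ref{measure} this tends to $0$ as $\ell\to\infty$.

By Lemma \ref{depth}, a return is of the second kind for at most $B$ of
the values $L=\kappa^{-j}$, $j\geq1$. So $f_2\to0$ along these values.

Given $\varepsilon>0$, choose $\ell$ and then $L\geq L_0$ such that
$f_1+(\ell+1)f_2\leq\varepsilon$. We take $L$ so large that
$\kappa L\geq2\ell+2$ and that $\kappa L>d_V(i)$ for every $V\in\VV$
which is not split on $\Sigma$.

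\smallskip\noindent\emph{Step 3: deep returns have frequency at most
$4B\varepsilon/(c_0\kappa)$.}

Fix $V\in\VV$, not split on $\Sigma$. An \emph{episode} of $V$ begins at
a return with $d_V\geq L$, provided that no episode of $V$ is under way.
It ends at the first later time with $d_V<0$. Every return that is deep
for $V$ belongs to an episode.

During an episode $d_V(\tau_n)$ is a supermartingale, bounded below by
$-C$ by Lemma \ref{depth}. Its conditional expectation drops by at least
$c_0$ at each deep return. By optional stopping, an episode that begins
with depth $d$ contains on average at most $(d+C)/c_0\leq2d/c_0$ such
returns, $L$ being large. It remains to bound the sum of the initial
depths.

If an episode begins at time $n$ with depth $d$, its \emph{prelude}
consists of the $\lfloor\kappa d\rfloor$ times before $n$. By Lemma
\ref{propagation}, $d_V\geq\kappa d\geq\kappa L$ throughout the prelude.
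So the prelude does not reach back to time $0$, and it starts after the
previous episode of $V$ has ended. Every return in the prelude thus has
$d_V<L$, and is of the second kind. It follows that each time in the
prelude, apart from the last $\ell$, is of the first kind or lies at
most $\ell$ steps before a time of the second kind. There are at least
$\kappa d/2$ such times.

A given time belongs to at most $B$ preludes. Indeed the preludes of one
subspace are disjoint, and each subspace concerned has $d_V\geq0$ at the
first return from that time on. Summing over all $V$ and all episodes
that begin before $T$, we get
\[
\sum d\leq\frac{2B}{\kappa}\Big(\#\{n<T\text{ of the first kind}\}
+(\ell+1)\,\#\{n<T\text{ of the second kind}\}\Big).
\]
Taking expectations proves Step 3.

\smallskip
The constants $B$, $c_0$ and $\kappa$ do not depend on $\varepsilon$.
For small $\varepsilon$, Steps 1 and 3 contradict each other. Hence
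$\PP(\mathcal E)=0$, and almost every direction of $\Sigma$ is
Morse--Smale.\qed

\section{Open problems.}\label{open}

By Theorem \ref{reduction}, the whole conjecture now depends on the
first question below.

\begin{enumerate}
\item Does every strict dilation surface have a hyperbolic closed
  geodesic? By Theorem \ref{main}, a counterexample would have a
  non-simple Jacobian at every point of its half plane.
\item If a given surface has one hyperbolic closed geodesic, is almost
  every direction of that same surface Morse--Smale?
\item Under the hypothesis of Theorem \ref{main}, do the remaining
  directions have Hausdorff dimension less than $1$?
\end{enumerate}

The situation of Proposition \ref{span}, with $V(X)$ a proper subspace,
does occur among translation surfaces. The Eierlegende Wollmilchsau in
genus $3$ is an example, see \cite{Aul}. The first question therefore
seems to need an idea beyond those used here.

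\appendix
\section{Variation of the Hodge norm.}

Write $H=H^1(\Sigma,\R)$, and let $F_\tau\subset H\otimes\C$ be the
space of holomorphic classes of $\Sigma_\tau$. We use two classical
facts, see \cite{Nag}. The space of holomorphic classes depends
holomorphically on the Beltrami coefficient, hence on $\tau$. A
$K$-quasiconformal map changes squared Hodge norms by a factor at most
$K$.

\begin{lemma}\label{lower}
If $\xi\in H$ is non-zero, then $\|\xi\|_\tau^{-2}$ is bounded above by
a positive harmonic function. In particular
$\inf_n\|\xi\|_{\tau_n}>0$ almost surely.
\end{lemma}

\begin{proof}
Choose a Lagrangian subspace $\Lambda\ni\xi$ and $v\in H$ with
$\langle v,\xi\rangle=1$. Let $\omega_\tau\in F_\tau$ be the class
congruent to $v$ modulo $\Lambda\otimes\C$. It is holomorphic in $\tau$
and its imaginary part lies in $\Lambda$. So
$\|\operatorname{Re}\omega_\tau\|^2
=\langle\operatorname{Re}\omega_\tau,\operatorname{Im}\omega_\tau\rangle
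=\langle v,\operatorname{Im}\omega_\tau\rangle$ is harmonic. Moreover
$1=\langle\operatorname{Re}\omega_\tau,\xi\rangle
\leq\|\operatorname{Re}\omega_\tau\|\,\|\xi\|$. A positive martingale is
almost surely bounded.
\end{proof}

\begin{lemma}\label{harmonic}
Let $V\subset H$ be a subspace and $Q_\tau(v,w)=\langle v,J_\tau w\rangle$.
The function $\log\det Q_\tau|_V$ is subharmonic. If it is harmonic, and
if $V$ is spanned by vectors $\gamma$ with
$\inf_\tau\|\gamma\|_\tau=0$, then $V$ is $J_\tau$-invariant for all
$\tau$.
\end{lemma}

\begin{proof}
Write $\tau=x+iy$. Holomorphy of $F_\tau$ means that
$\partial_yJ=J\partial_xJ$. The derivatives of $Q$ are
$Q(\cdot,\Psi_x\cdot)$ and $Q(\cdot,\Psi_y\cdot)$, where
$\Psi_x=-\partial_yJ$ and $\Psi_y=\partial_xJ$. These operators are
symmetric for $Q$, and they satisfy $\Psi_y=J\Psi_x$ and
$\partial_x\Psi_x+\partial_y\Psi_y=0$. If $\pi$ is the $Q$-orthogonal
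projection onto $V$, differentiating twice gives
\[
\Delta\log\det Q|_V
=\sum_{\Psi=\Psi_x,\Psi_y}\big(\operatorname{tr}(\pi\Psi^2\pi)
-\operatorname{tr}(\pi\Psi\pi)^2\big)
=\sum_{\Psi=\Psi_x,\Psi_y}\|(1-\pi)\Psi\pi\|_{\mathrm{HS}}^2 ,
\]
where $\operatorname{tr}(\pi\Psi\pi)^2$ is the trace of the square.

Suppose that this vanishes, so that $\Psi_x$ and $\Psi_y$ preserve $V$.
Whenever they preserve a constant subspace $W$, its orthogonal
complement $W^\perp$ is constant too. Indeed, for fixed $w$, the form
$Q(\cdot,w)|_W$ solves a linear differential equation. So $V^\perp$ is
constant, and so are its symplectic complement $JV$ and the space
$V_1=V\cap JV$. As $\Psi_y=J\Psi_x$, both operators map $V$ into $V_1$.
Hence $V_2=V\cap V_1^\perp$ is constant. It is preserved by $\Psi_x$ and
$\Psi_y$ and mapped into $V_1$, so they vanish on it. The Hodge norm is
thus constant on $V_2$. The component of each $\gamma$ in $V_2$ has norm
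at most $\inf_\tau\|\gamma\|_\tau=0$, and so $V=V_1$.
\end{proof}

For $z\in\Hy$, the space $F_\tau$ is the graph of a linear map
$Z_\tau:F_z\to\overline{F_z}$, holomorphic in $\tau$, with $Z_z=0$. For
$\omega\in F_z$ the class $\omega_\tau=\omega+Z_\tau\omega$ satisfies
$\|\omega_\tau\|^2_\tau=\|\omega\|_z^2-\|Z_\tau\omega\|_z^2$.

\begin{lemma}\label{defect}
Let $V\subset H$ be symplectic. Put $p=p_V$,
$p^\pm=\frac12(p\mp JpJ)$ and $\nu(\tau)=\|p^-\|_\tau$.
\begin{enumerate}
\item We have $\nu\leq\|p\|\leq1+2\nu$. Moreover $\nu=0$ exactly when
  $p$ is orthogonal, that is, when $V$ is $J$-invariant.
\item If $\nu(z)\neq0$, there are unit vectors $\omega,\omega'\in F_z$
  with $\|p^+\omega\|+\|p^+\omega'\|\geq1$ such that, on every
  hyperbolic circle about $z$, the mean of
  \[
  \log\nu(\tau)-\tfrac12\|Z_\tau\omega\|_z^2
  -\tfrac12\|Z_\tau\omega'\|_z^2
  \]
  is at least $\log\nu(z)$. In particular $\log\nu$ is subharmonic.
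\end{enumerate}
\end{lemma}

\begin{proof}
The $Q$-adjoint of $p$ is $-JpJ$. So $p^+$ is symmetric and commutes
with $J$, while $p^-$ is skew and anticommutes with $J$. The identity
$p^2=p$ splits into
\[
(p^+)^2-p^+=-(p^-)^2,\qquad p^+p^-+p^-p^+=p^- .
\]
The first equation gives $\|p^+\|\leq1+\nu$, and (1) follows.

The operator $p^+$ preserves the Lagrangian $F_\tau$, and $p^-$ maps it
to its conjugate. So $\nu(\tau)$ is the maximum of
$|\langle p\omega,\omega'\rangle|=|\langle p^-\omega,\omega'\rangle|$
over unit vectors of $F_\tau$. Take a maximising pair at $z$. The second
equation gives
\[
\nu(z)=|\langle p^-\omega,p^+\omega'\rangle
+\langle p^-p^+\omega,\omega'\rangle|
\leq\nu(z)\big(\|p^+\omega'\|+\|p^+\omega\|\big).
\]
For every $\tau$ we have
\[
\log\nu(\tau)\geq\log|\langle p\omega_\tau,\omega'_\tau\rangle|
-\tfrac12\log\big(1-\|Z_\tau\omega\|_z^2\big)
-\tfrac12\log\big(1-\|Z_\tau\omega'\|_z^2\big).
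\]
The first term on the right is subharmonic and equals $\log\nu(z)$ at
$z$. Averaging over a circle proves (2).
\end{proof}

\begin{thebibliography}{EMM15}

\bibitem[ABW]{ABW} P. Apisa, M. Bainbridge and J. Wang,
\emph{Moduli spaces of complex affine and dilation surfaces},
arXiv:2204.05257.

\bibitem[Aul]{Aul} D. Aulicino,
\emph{Affine manifolds and zero Lyapunov exponents in genus 3},
arXiv:1409.5180.

\bibitem[BFG]{BFG} A. Boulanger, C. Fougeron and S. Ghazouani,
\emph{Cascades in the dynamics of affine interval exchange
transformations}, arXiv:1701.02332.

\bibitem[BG]{BG} A. Boulanger and S. Ghazouani,
\emph{$\SLtR$-dynamics on the moduli space of one-holed tori},
arXiv:1912.08154.

\bibitem[BGT]{BGT} A. Boulanger, S. Ghazouani and G. Tahar,
\emph{Closed geodesics in dilation surfaces}, arXiv:2110.06061.

\bibitem[BS]{BS} J. Bowman and S. Sanderson,
\emph{Angels' staircases, Sturmian sequences, and trajectories on
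homothety surfaces}, J. Mod. Dyn. 16 (2020).

\bibitem[DFG]{DFG} E. Duryev, C. Fougeron and S. Ghazouani,
\emph{Affine surfaces and their Veech groups}, arXiv:1609.02130;
published as \emph{Dilation surfaces and their Veech groups},
J. Mod. Dyn. 14 (2019).

\bibitem[EMa]{EMa} A. Eskin and H. Masur,
\emph{Asymptotic formulas on flat surfaces},
Ergodic Theory Dynam. Systems 21 (2001).

\bibitem[EMi]{EMi} A. Eskin and M. Mirzakhani,
\emph{Invariant and stationary measures for the $\SLtR$ action on moduli
space}, Publ. Math. IH\'ES 127 (2018).

\bibitem[EMM]{EMM} A. Eskin, M. Mirzakhani and A. Mohammadi,
\emph{Isolation, equidistribution, and orbit closures for the $\SLtR$
action on moduli space}, Ann. of Math. 182 (2015).

\bibitem[Fil]{Filip} S. Filip,
\emph{Semisimplicity and rigidity of the Kontsevich--Zorich cocycle},
Invent. Math. 205 (2016).

\bibitem[For]{Forni} G. Forni,
\emph{Deviation of ergodic averages for area-preserving flows on
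surfaces of higher genus}, Ann. of Math. 155 (2002).

\bibitem[Gh1]{Gh1} S. Ghazouani,
\emph{Teichm\"uller dynamics, dilation tori and piecewise affine circle
homeomorphisms}, arXiv:1803.10129.

\bibitem[Gh2]{Gh2} S. Ghazouani,
\emph{Une invitation aux surfaces de dilatation}, arXiv:1901.08856.

\bibitem[HW]{HW} M. Haberle and J. Wang,
\emph{A full study of the dynamics on one-holed dilation tori},
arXiv:2012.04159.

\bibitem[KMS]{KMS} S. Kerckhoff, H. Masur and J. Smillie,
\emph{Ergodicity of billiard flows and quadratic differentials},
Ann. of Math. 124 (1986).

\bibitem[Lio]{Liousse} I. Liousse,
\emph{Dynamique g\'en\'erique des feuilletages transversalement affines
des surfaces}, Bull. Soc. Math. France 123 (1995).

\bibitem[\L oj]{Loj} S. \L ojasiewicz,
\emph{Sur le probl\`eme de la division}, Studia Math. 18 (1959).

\bibitem[MW]{MW} Y. Minsky and B. Weiss,
\emph{Nondivergence of horocyclic flows on moduli space},
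J. Reine Angew. Math. 552 (2002).

\bibitem[Nag]{Nag} S. Nag,
\emph{The complex analytic theory of Teichm\"uller spaces}, Wiley, 1988.

\bibitem[Tah]{Tahar} G. Tahar,
\emph{Horizon saddle connections and Morse--Smale dynamics of dilation
surfaces}, arXiv:2107.11745.

\bibitem[Ve1]{V1} W. Veech,
\emph{Flat surfaces}, Amer. J. Math. 115 (1993).

\bibitem[Ve2]{V2} W. Veech,
\emph{Delaunay partitions}, Topology 36 (1997).

\end{thebibliography}

\end{document}
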